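\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CP}{\mathbb{C}P}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}
\title{Growth of the inertia groups of complex projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost all $n$ divisible by $4$, we show that the inertia group of $\CP^n$ is non-trivial, and that its $2$-rank is at least a constant times $\log n$. The proof rests on a linear bound for the degrees of the self maps in the periodicity theorem at the prime $2$. We also determine the inertia group for $9\leq n\leq 15$. It is trivial for $n=9$, contrary to a theorem of Basu and Kasilingam, and it is first non-trivial for $n=10$. As applications we obtain exotic spheres, and exotic negatively curved smoothings of complex hyperbolic manifolds, in almost all even dimensions not congruent to $4$ modulo $8$.
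\end{abstract}
\maketitle

\section{Introduction}

Milnor \cite{Mil} discovered that a topological manifold can carry several smooth structures. For the sphere $S^m$ with $m\geq5$, Kervaire and Milnor \cite{KM} arranged these structures into a finite abelian group $\Theta_m$ and related it to the stable homotopy group $\pi_m^s$. By connected sum, $\Theta_m$ acts on the smooth structures of any closed oriented $m$-manifold $M$. The stabilizer of the given structure is the inertia group $I(M)$.

Kawakubo \cite{Kaw} showed that $I(\CP^n)=0$ for $n\leq 8$. Larger $n$ were taken up by Basu and Kasilingam. Their main theorem \cite[Theorem 3.11]{BK} asserts that $I(\CP^9)$ is $\Z/2$ or $\Z/4$, that $I(\CP^{13})\supseteq\Z/2$, and that for each prime $p\geq7$ one has $I(\CP^n)\supseteq \Z/p$ for a finite list of $n$. These dimensions together have density zero. Other work has concentrated on spheres \emph{outside} the inertia group. Farrell and Jones \cite{FJ} found such spheres for $n\equiv1\pmod 4$, and Basu and Biswas \cite{BB} and Hou, Kong and Xu \cite{HKX} found them in further residue classes. The last three authors also prove that $\CP^n$ has an exotic smooth structure, not necessarily a connected sum, for a set of $n$ of density one. Here we ask: {\it how often is $I(\CP^n)$ non-trivial, and how large is it?}

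Our main result is that there is a constant $c>0$ with
$$I(\CP^n)\supseteq(\Z/2)^{\lceil c\log n\rceil}\qquad\text{for almost all $n$ divisible by $4$}$$
(cf. Theorem \ref{summary}). We also give explicit arithmetic progressions with $I(\CP^n)\neq0$ in the other three classes modulo $4$. We know of no earlier result giving non-triviality on a set of positive density, or showing that the ranks are unbounded. In low dimensions we compute $I(\CP^n)$ for all $n\leq15$. It turns out that $I(\CP^9)=0$, so the first assertion of the theorem of \cite{BK} is incorrect. Remark \ref{error} locates the error.

The main new ingredient concerns the periodicity theorem of Hopkins and Smith \cite{HS}. If $v$ is a $v_h$-self map of a finite $2$-local spectrum $Z$, we prove that $Z/v^i$ has a $v_{h+1}$-self map of degree $O(i)$ (cf. Theorem \ref{linear}). This realizes in homotopy many of the divided $\beta$-elements of Miller, Ravenel and Wilson \cite{MRW}, and their products with $\eta\sigma$ lie in the inertia groups. At the prime $2$, self maps of explicit degree are known on some small complexes \cite{BHHM,BMQ}. For $p\geq5$, Oka \cite{Oka} constructed $v_2^{p^k}$-self maps of $S/(p,v_1^j)$ for $j$ up to a constant times $2^k$, and deduced that the $p$-ranks of the stable stems are unbounded.\footnote{A linear bound for $p\geq5$ is asserted by Lin \cite{Lin}. To our knowledge it depends on the survival of the classes $h_0h_k$, which is now regarded as open. We do not use it.} Our passage from self maps to ranks follows his idea. The self maps come from Burklund's structured Moore spectra \cite{Bur} and a form of the Kudo transgression theorem, in the spirit of the use of power operations in \cite{BMMS}.

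The same elements show that $\Theta_{2n}/I(\CP^n)$ has $2$-rank at least $c\log n$ for almost all $n\not\equiv2\pmod4$ (cf. Theorem \ref{index}). This has consequences for exotic spheres and for complex hyperbolic manifolds. We do not settle whether $I(\CP^n)\neq0$ for all large $n$, or even for almost all $n$ not divisible by $4$, and our constants are not explicit.\\

\noindent
{\bf Organisation of the paper:} Section 2 describes $I(\CP^n)$ in terms of the cokernel of $J$. Section 3 contains the low dimensional computations, the bound in the periodicity theorem, and the proof of the main theorem. The geometric applications are in section 4.\\

\noindent
{\bf Notation:} Manifolds are closed and oriented, and diffeomorphisms preserve orientation. We write $S$ for the sphere spectrum and $\CP_k^n=\CP^n/\CP^{k-1}$. Elements of $\pi_*^s$ carry Toda's names \cite{Tod}. For a finite abelian group $A$ we put $\rk A=\dim_{\F_2}A/2A$. This is subadditive in exact sequences and does not increase on passing to subgroups or quotients. A statement holds for \emph{almost all} $n$ in a set if, for some $\delta>0$, the number of exceptions $n\leq T$ is $O(T^{1-\delta})$.

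\section{Inertia groups and the cokernel of $J$}

We first translate the problem into homotopy theory. Throughout, $n\geq3$.

\begin{defn}
The inertia group $I(M)\subset\Theta_m$ of a smooth $m$-manifold $M$ consists of the $\Sigma$ for which $M\#\Sigma$ is diffeomorphic to $M$. The concordance inertia group $I_c(M)$ consists of the $\Sigma$ for which the smoothings $M\#\Sigma$ and $M$ are concordant.
\end{defn}

\begin{theorem}[{\cite[Theorem 4.2]{Kas}}]\label{conc}
$I(\CP^n)=I_c(\CP^n)$.
\end{theorem}

Let $f:\CP^n\to S^{2n}$ be the collapse map and $\pi:S^{2n-1}\to\CP^{n-1}$ the attaching map of the top cell. For a pointed space $Y$ there is an exact sequence
$$[\Sigma\CP^{n-1},Y]\xrightarrow{\ \partial\ }\pi_{2n}Y\xrightarrow{\ f^*\ }[\CP^n,Y],\qquad \partial g=g\circ\Sigma\pi .$$
By smoothing theory \cite{KS}, $\Theta_{2n}=\pi_{2n}(Top/O)$, and $I_c(\CP^n)$ is the kernel of $f^*$ for $Y=Top/O$.

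Let $C$ be the $2$-primary space $\mathit{cok}\,J$. It comes with a map $C\to SG_{(2)}$ and has the following properties. For the first two see \cite[Chapter 5]{MM}; the third is due to Hodgkin and Snaith \cite{HoSn}.
\begin{itemize}
\item[(C1)] The composite $C\to(G/O)_{(2)}$ is the inclusion of a factor in a splitting of spaces $(G/O)_{(2)}\simeq BSO_{(2)}\times C$.
\item[(C2)] For $k>0$, $\pi_kC$ maps isomorphically onto a complement in $(\pi_k^s)_{(2)}$ of the subgroup generated by $\im J$ and Adams' $\mu$-family. For even $k$ that subgroup has order at most $2$.
\item[(C3)] The reduced complex $K$-homology of $C$ vanishes.
\end{itemize}

Part (i) of the next theorem is proved as in \cite[\S2]{BK}, where $n\equiv 1\pmod 4$.

\begin{theorem}\label{red}
{\rm(i)} The map $\psi:Top/O\to G/O$ embeds $\Theta_{2n}$ in $\pi_{2n}(G/O)$, and identifies $I(\CP^n)$ with $\partial[\Sigma\CP^{n-1},G/O]$.\\
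{\rm(ii)} The $2$-primary part of $I(\CP^n)$ is $\partial[\Sigma\CP^{n-1},C]\subset\pi_{2n}C$.\\
{\rm(iii)} If $\theta\in\pi_{2n}^s$ and $\theta\circ f$ is stably null, then the image of $\theta$ in $\pi^s_{2n}/\im J\subset\pi_{2n}(G/O)$ lies in $I(\CP^n)$.
\end{theorem}

\begin{proof}
The odd homotopy groups of $G/Top$ vanish, so $[\Sigma X,G/Top]=0$ for every finite complex $X$ with only even cells. The cases $X=S^{2n}$ and $X=\CP^n$ show that $\psi_*$ is injective on $\Theta_{2n}$ and on $[\CP^n,Top/O]$. The case $X=\CP^{n-1}$ shows that $f^*$ is injective on $\pi_{2n}(G/Top)$, so the kernel of $f^*$ on $\pi_{2n}(G/O)$ is contained in $\Theta_{2n}$. With Theorem \ref{conc} this gives (i).

Part (ii) follows from (C1), because $[\Sigma\CP^{n-1},BSO]=\widetilde{KO}^{-1}(\CP^{n-1})=0$ \cite{Fuj}. For (iii), the space $SG$ is equivalent to the base point component of $\Omega^\infty S$, so $f^*\theta$ vanishes already in $[\CP^n,SG]$.
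\end{proof}

The next section addresses the following problem.

\begin{prob}\label{problem}
Is $I(\CP^n)\neq0$ for all sufficiently large $n$? How fast does it grow?
\end{prob}

\section{Computations in stable homotopy}

Say that $\theta\in\pi_*^s$ \emph{dies on $\CP^n$} if $\theta\circ f$ is stably null. Such elements form an ideal, which contains $g\circ\pi$ for every stable map $g$ from $\CP^{n-1}$ to a sphere. The attaching maps $\eta$, $\nu$ and $\alpha_1$ are read off from
$$Sq^2x^k=kx^{k+1},\qquad Sq^4x^k=\tbinom k2x^{k+2},\qquad P^1x^k=kx^{k+p-1},$$
where $x$ generates $H^2(\CP^n)$. We also use that at the prime $3$ the space $\Sigma\CP^n$ is a wedge of two complexes, with cells in dimensions congruent to $1$ and to $3$ modulo $4$ respectively.

Case (b) of the following proposition is the argument of \cite[Theorem 3.6]{BK}, and case (d) is that of \cite[Theorem 3.9]{BK}.

\begin{prop}\label{dies}
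Let $n\geq5$. The following elements die on $\CP^n$.
\begin{itemize}
\item[(a)] $\eta$, if $n$ is even.
\item[(b)] $\nu^2$, if $n\equiv1\pmod4$.
\item[(c)] $\epsilon$, if $n\equiv2\pmod4$.
\item[(d)] $\alpha_1\in\pi^s_{2p-3}$, if $p\leq n$ is an odd prime and $p\nmid n+1$.
\item[(e)] The $3$-primary element $\beta_1\in\pi_{10}^s$, if $3\mid n$.
\end{itemize}
\end{prop}

\begin{proof}
We work stably and localize at the prime in question. In (a), let $g$ be the collapse onto $S^{2n-2}$. In (d), $\CP_{n-p+1}^{n-1}$ is a wedge of spheres, and we let $g$ be the projection onto the lowest one.

In (b), $\CP^{n-1}_{n-2}=S^{2n-4}\cup_\eta e^{2n-2}$. Its homotopy in degree $2n-1$ is generated by $\nu$ on the bottom cell, and $\pi$ is an odd multiple of this generator. Let $g$ extend $\nu$.

In (c), $\CP^{n-1}_{n-3}$ is a sphere with two cells attached, by $\eta$ and by an odd multiple of $\nu$. Since $\pi_5^s=0$, the map $\pi$ is a sum of coextensions $2k\tilde\nu+\tilde\eta$. Let $g$ extend $2\nu$. Then $g\circ 2k\tilde\nu\in2\pi_8^s=0$, while $g\circ\tilde\eta$ runs through $\langle2\nu,\nu,\eta\rangle=\{\epsilon,\epsilon+\eta\sigma\}$ as $g$ varies.

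In (e), $\CP^n_{n-4}$ has a summand with cells in dimensions $2n-8$, $2n-4$, $2n$, each attached to the one before by $\pm\alpha_1$. If $g$ extends $\alpha_1$, then $g\circ\pi=\pm\langle\alpha_1,\alpha_1,\alpha_1\rangle=\pm\beta_1$.
\end{proof}

\subsection{Computations in dimensions 18 to 30}

We take the stable stems in this range from \cite{Tod}, \cite[Appendix A3]{Rav} and \cite{IWX}. By (C2), $\pi_kC=0$ for $k=3,5,7,11,13$, and
$$\pi_9C=\pi_8C\circ\eta,\quad \pi_{15}C=\Z/2\{\kappa\eta\},\quad\pi_{19}C=\Z/2\{\bar\sigma\},\quad\pi_{26}C=\Z/2\{\nu^2\bar\kappa\}.$$
We use the relations $\eta^2\kappa=0$, $\eta\bar\sigma=0$, $\nu^2\kappa=4\bar\kappa\neq0$ and $\langle\eta,\nu,\eta\rangle=\nu^2$. At the prime $3$, the only non-zero odd homotopy groups of $G/O$ below degree $27$ are generated by $\alpha_1\beta_1$ in degree $13$ and $\alpha_1\beta_1^2$ in degree $23$.

\begin{lemma}\label{seven}
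For $m\geq7$, every map $\Sigma\CP^m\to C$ factors up to homotopy through $\Sigma\CP_7^m$.
\end{lemma}

\begin{proof}
It suffices to show that $[\Sigma\CP^6,C]=0$. Only the $9$-cell can contribute. But $\pi_9C=\pi_8C\circ\eta$, and the composite $\Sigma\CP^4\to S^9\xrightarrow{\eta}S^8$ is null because the $9$-cell is attached to the $7$-cell by $\eta$.
\end{proof}

\begin{theorem}\label{low}
For $9\leq n\leq15$ the inertia groups are as follows.
$$\begin{array}{c|ccccccc}
n&9&10&11&12&13&14&15\\ \hline
|\Theta_{2n}|&16&24&4&2&12&2&3\\
I(\CP^n)&0&\Z/2&0&\Z/2&\Z/2&\Z/2&\Z/3\\
\text{generator}&&4\bar\kappa&&\eta\sigma\eta^*&\nu^2\bar\kappa&\epsilon\bar\kappa&\beta_1^3
\end{array}$$
\end{theorem}

The lower bound for $n=13$ is in \cite{BK}. The upper bound for $n=10$ also follows from \cite{HKX} and \cite{BB}.

\begin{proof}
\emph{The case $n=9$.} By Theorem \ref{red} and Lemma \ref{seven}, each element of $I(\CP^9)$ is a composite $S^{18}\to\Sigma\CP_7^8=S^{15}\cup_\eta e^{17}\to C$. The first map is a multiple of $\nu$ on the bottom cell. Since $\kappa\eta\nu=0$, the composite vanishes.

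\emph{The case $n=10$, at the prime $2$.} The Hopf bundle over $\CP^3$ has $J$-order $24$ \cite{AW}, so $2$-locally
\begin{equation}\label{split}
\CP_8^{11}\simeq S^{16}\vee\Sigma^{16}\CP^3 .
\end{equation}
Suppose that $g:\Sigma\CP_7^9\to C$ is null on the bottom cell. Then it factors through $\Sigma\CP_8^9$, and $\partial g\in\pi_{19}C\circ\eta=0$ by \eqref{split}. Thus $\partial g$ depends only on the restriction of $g$ to the bottom cell, which lies in $\pi_{15}C=\Z/2$. So the image of $\partial$ has order at most $2$.

Now consider the connecting map
$$(\eta,\nu'):\CP_8^{10}=S^{16}\vee(S^{18}\cup_\eta e^{20})\to S^{15},$$
which is null on $\CP_7^{10}$. Here $\nu'$ extends an odd multiple of $\nu$, because $Sq^4x^7=x^9$. Since $\kappa\eta^2=0$ and $\langle\eta,\nu,\eta\rangle=\nu^2$, its composite with $\kappa\eta$ is the collapse onto $S^{20}$ followed by $\kappa\nu^2=4\bar\kappa$. Hence $4\bar\kappa$ dies on $\CP^{10}$. It follows that $\partial g\neq0$ exactly when $g$ is non-trivial on the bottom cell.

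\emph{The case $n=11$.} By the last sentence, any $g:\Sigma\CP_7^{10}\to C$ is null on the bottom cell, and so factors through $\Sigma\CP_8^{10}$. The top cell of $\CP^3$ is stably attached by an even multiple of $\nu$ on the $2$-cell. By \eqref{split}, $\partial g\in\pi_{19}C\circ2\nu=0$.

\emph{The cases $12\leq n\leq15$.} The listed elements lie in the inertia groups by Proposition \ref{dies} and Theorem \ref{red}(iii). For $n=12,14,15$ they generate $\Theta_{2n}$. For $n=13$ the element generates $\pi_{26}C$, which contains the $2$-primary part of the inertia group.

\emph{The prime $3$ for $n=10$ and $n=13$.} We use the wedge summand of $\Sigma\CP^n$ containing the top cell. For $n=13$ its lower cells have dimensions $3,7,\dots,23$, so the image of $\partial$ lies in $\alpha_1\beta_1^2\cdot\pi_3^s=0$. For $n=10$ they have dimensions $5,9,13,17$. The quotient by the first two is $S^{13}\vee S^{17}$, as $P^1x^6=0$. So the image of $\partial$ lies in $\alpha_1\beta_1\cdot\pi_7^s$, which is zero because $\alpha_1\alpha_2=0$.
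\end{proof}

\begin{remark}\label{error}
The proof of \cite[Theorem 3.3]{BK} claims that $2\sigma$, on the bottom cell of $\Sigma\CP_3^9$, fails to extend over the top cell, with obstruction $4\nu^*\in\pi_{18}^s$. One can see directly that it does extend. A generator of $\pi_7U$ extends to a map $\Sigma\CP_3^9\to U$, because the even homotopy groups of $U$ vanish. The composite $U\to SO\to SG$ sends this generator to twice a generator of $\pi_7^s$. In \cite{BK} the obstruction is a sum of two Toda brackets, each evaluated as $2\nu^*$, so a sign would account for the discrepancy. The geometric applications in \cite[\S4]{BK} use only spheres outside the inertia group and are unaffected.
\end{remark}

\subsection{A linear bound in the periodicity theorem}

From now on spectra are $2$-local. A filtered spectrum is a diagram $\cdots\to R^{t+1}\to R^t\to\cdots$. Filtered spectra form a symmetric monoidal $\infty$-category under Day convolution, and we use the theory of $\E_k$-algebras from \cite{Lur}. In particular, the left modules over an $\E_2$-algebra $B$ form a monoidal category. An $\E_2$-map $B\to R$ induces a monoidal base change functor and makes $R$ an $\E_1$-$B$-algebra.

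\begin{prop}\label{power}
Let $R$ be an $\E_2$-algebra in filtered spectra, and let $w\in\pi_d(R^t/R^{t+1})$ with $d>0$ even. Let $r\geq0$, $a\geq1$ and $N=2^{r+a}$. Then the image of $w^N$ in $\pi_{Nd}(R^{Nt}/R^{Nt+1}\wedge S/2^a)$ lifts to
$$\pi_{Nd}\big(R^{Nt}/R^{Nt+2^r+1}\wedge S/2^a\big).$$
\end{prop}

\begin{proof}
We construct a universal example and show that the relevant part of it has only two cells.

\emph{Step 1: the universal example.} Let $S^m(t)$ be the filtered spectrum corepresenting $R\mapsto\pi_mR^t$, and let $\tau:S^m(t)\to S^m(t+1)$ be the canonical map. The class $w$ is represented by a map $y:S^{d-1}(t+1)\to R$ together with a nullhomotopy of $y\tau$.

Let $B$ be the free $\E_2$-algebra on $S^{d-1}(t+1)$, with generator also called $y$. Let $X$ be the $\E_1$-$B$-algebra obtained by freely adjoining a nullhomotopy of $y\tau$. That is, $X$ is the pushout of the two maps from the free $\E_1$-$B$-algebra on $S^{d-1}(t)$ to $B$ given by $y\tau$ and by $0$. The data above define a map $X\to R$ of filtered $\E_1$-algebras. Giving the generators \emph{length} one, we get a multiplicative splitting $X=\bigvee_{N\geq0}X_N$.

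The functor $\gr$ is symmetric monoidal, preserves colimits and kills $\tau$. So $\gr X$ is the smash product of $\gr B$ with the free $\E_1$-algebra on a class of degree $d$ and filtration $t$. This class maps to $w$, and we give it the same name. Ignoring gradings, $\gr B=\Sigma^\infty_+\Omega^2S^{d+1}$. Hence \cite{CLM}
$$H_*(\gr X;\F_2)=\F_2[w,y_0,y_1,\dots],$$
where $y_i$ has length $2^i$, degree $2^id-1$ and filtration $2^i(t+1)$. Define the \emph{weight} of a monomial as its filtration minus $t$ times its length. Then $w$ has weight $0$ and $y_i$ has weight $2^i$. The filtration of $X_N$ is finite, with weights from $0$ to $N$.

\emph{Step 2: for $N\geq1$ the underlying spectrum $X_N^{Nt}$ is acyclic.} In this step we forget filtrations. Projection to length zero gives maps $B\to S$ and $X\to S$. The second is an equivalence in lengths $0$ and $1$, since $X_1$ is the cone on $S^{d-1}$. Base change gives a map of $\E_1$-algebras
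$$S\wedge_BX\to S\wedge_BS=\Sigma_+^\infty\Omega S^{d+1},$$
again an equivalence in lengths $0$ and $1$. The source is free on $S^d$. Both sides therefore have polynomial homology on one class of length one, and the map is a homology isomorphism. So the fibre $X'$ of $X\to S$ has $S\wedge_BX'$ acyclic. If $X'$ had homology, then in the least length where it did, it would have the same homology as $S\wedge_BX'$. Hence $X'$ is acyclic.

\emph{Step 3: the differentials.} The filtration of $X$ gives a multiplicative spectral sequence with $E^1=\F_2[w,y_0,y_1,\dots]$. The differential $d^m$ preserves length and raises weight by $m$. The $y_i$ come from $B$ and are permanent cycles. Suppose that some page is $\F_2[w^{2^i},y_i,y_{i+1},\dots]$. In length $2^i$ it has basis $w^{2^i},y_i$, so by Step 2 the next differential is $d^{2^i}w^{2^i}=y_i$. The page after that is $\F_2[w^{2^{i+1}},y_{i+1},\dots]$. By induction, the complete list of differentials is
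\begin{equation}\label{diffs}
d^{2^i}\big(w^{2^iu}\,y_i^e\,z\big)=w^{2^i(u-1)}\,y_i^{e+1}\,z,
\end{equation}
where $u$ is odd, $e\geq0$, and $z$ is a monomial in $y_{i+1},y_{i+2},\dots$.

\emph{Step 4: truncation.} For $N=2^k$ with $k>r$, put $Q_N=X_N^{Nt}/X_N^{Nt+2^r+1}$. A basis of $H_*(Q_N;\F_2)$ is given by those sources in \eqref{diffs}, of length $N$, whose weight $l$ satisfies $l\leq2^r<l+2^i$.

For $i=k$ the only source is $w^N$, and it qualifies. For $i<k$ the length is divisible by $2^{i+1}$, so $e$ is odd and $l$ is an odd multiple of $2^i$. Then $l\leq 2^r$ gives $i\leq r$. Now $l$ and $2^r$ are both multiples of $2^i$, so $l=2^r$ and $i=r$. The source is $w^{N-2^r}y_r$.

Thus $H_*(Q_N;\F_2)$ has two basis elements: $p_N$ in degree $Nd$, represented by $w^N$, and $q_N$ in degree $Nd-1$, represented by $w^{N-2^r}y_r$. As $Q_N$ is finite, its projection to weight zero fits into a cofibre sequence
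\begin{equation}\label{twocell}
Q_N\to S^{Nd}\xrightarrow{\ m_N\ }S^{Nd},\qquad m_N\in2\Z_{(2)}.
\end{equation}

\emph{Step 5: the degree $m_N$.} The product of $X$ induces $Q_N\wedge Q_N\to Q_{2N}$. From the representatives we see that $p_N^2=p_{2N}$ and $p_Nq_N=q_Np_N=q_{2N}$ in mod $2$ homology. On cellular chains these three products therefore have odd coefficients $\lambda,\mu,\mu'$. Compatibility with the boundary gives $\lambda m_{2N}=(\mu+\mu')m_N$. So $2m_N$ divides $m_{2N}$, and by induction $2^{k-r}$ divides $m_{2^k}$.

For $N=2^{r+a}$, the degree $m_N$ therefore kills the bottom class of $S^{Nd}\wedge S/2^a$. By \eqref{twocell} this class lifts to $Q_N\wedge S/2^a$. Its image under $X\to R$ is the required lift.
\end{proof}

We apply this to an Adams tower. We need three results of Hopkins and Smith \cite{HS}. A finite spectrum of type $h\geq1$ has a $v_h$-self map which acts on $K(h)$-homology as a power of $v_h$. Any two $v_h$-self maps of it have a common iterate. A thick subcategory containing one finite spectrum of type $h$ contains them all. We also need Burklund's theorem \cite[Theorem 1.3]{Bur} that for all $h$ and $k$ there is a finite spectrum of type $h$ which is an $\E_k$-algebra.

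\begin{theorem}\label{linear}
Let $Z$ be a finite $2$-local spectrum of type $h\geq1$ with a $v_h$-self map $v$. There is an integer $D>0$ such that, whenever $1\leq i\leq2^r$, the cofibre $Z/v^i$ has a self map of degree $2^rD$ which is an isomorphism on $K(h+1)$-homology.
\end{theorem}

\begin{proof}
Put $K=K(h+1)$ and $M=Z/v^i$. Choose a finite $\E_3$-algebra $F$ of type $h+1$, and let $\bar F$ be the fibre of its unit. The cobar construction $F^\bullet=F^{\wedge(\bullet+1)}$ is a cosimplicial $\E_2$-algebra. Its tower of partial totalizations $T_j=\Tot_jF^\bullet$ is the tower of cofibres of the maps $\bar F^{\wedge(j+1)}\to S$ \cite[Proposition 2.14]{MNN}.

\emph{Step 1: a retraction.} Choose $b\geq1$ with $2^b\cdot\mathrm{id}_Z=0$ and put $a=2b$. Then $2^a\cdot\mathrm{id}_M=0$ for every $i$, so $M\to S/2^a\wedge M$ has a retraction.

Say that $Y$ has exponent $k$ if $\bar F^{\wedge k}\wedge Y\to Y$ is null. Exponents pass to retracts and add in cofibre sequences, and the ring $F$ has exponent $1$. By the thick subcategory theorem, $Z/v$ has exponent $2^s$ for some $s$. The spectrum $M$ is built from $i$ suspensions of $Z/v$, so it has exponent $j=2^{s+r}$. Hence $M\to T_{j-1}\wedge M$ has a retraction as well. Writing $\iota:S\to T_{j-1}\wedge S/2^a$ for the unit, we obtain
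$$\rho:T_{j-1}\wedge S/2^a\wedge M\to M\qquad\text{with}\quad\rho\circ(\iota\wedge1)=\mathrm{id}_M .$$

\emph{Step 2: a periodicity class.} Choose a $v_{h+1}$-self map $g$ of $F$, acting on $K_*F$ as a power of $v_{h+1}$. Both $g\wedge1$ and $1\wedge g$ are $v_{h+1}$-self maps of $F\wedge F$, so after replacing $g$ by an iterate we may assume that they agree. Let $w\in\pi_dF$ be the composite of the unit with $g$. Then $d>0$ is even, $w\wedge1=1\wedge w$, and the $K$-Hurewicz image of $w$ is $v_{h+1}^e\cdot1$ for some $e$. The numbers $a$, $s$ and $d$ do not depend on $i$ or $r$.

\emph{Step 3: lifting a power of $w$.} The Whitehead tower is lax symmetric monoidal, so $R^t=\Tot(\tau_{\geq t}F^\bullet)$ defines an $\E_2$-algebra in filtered spectra. The ring $\bigoplus_t\pi_t(R^t/R^{t+1})$ is the equalizer of the two maps $\pi_*F\to\pi_*(F\wedge F)$, and so contains $w$. Put $N=2^aj$ and $t=Nd$. By Proposition \ref{power}, $w^N$ lifts to $\pi_t(R^t/R^{t+j+1}\wedge S/2^a)$. Consider the maps
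$$R^t/R^{t+j+1}=\Tot\tau_{[t,t+j]}F^\bullet\to\Tot_j\tau_{[t,t+j]}F^\bullet\leftarrow\Tot_j\tau_{\geq t}F^\bullet\to T_j .$$
The fibre of the middle map is $\Tot_j\tau_{\geq t+j+1}F^\bullet$, which has no homotopy below degree $t+1$. So the middle map is an isomorphism on $\pi_t(-\wedge S/2^a)$. All three maps are compatible with projection to cosimplicial degree zero. Hence the image of $w^N$ in $\pi_t(F\wedge S/2^a)$ lifts to $\pi_t(T_j\wedge S/2^a)$. Let $\bar w$ be the image of such a lift in $\pi_t(T_{j-1}\wedge S/2^a)$.

\emph{Step 4: the self map.} The map $K\to K\wedge F$ is split injective, so $\bar F^{\wedge(j+1)}\to\bar F^{\wedge j}$ becomes null after smashing with $K$. Since $\bar w$ comes from $T_j$, its $K$-Hurewicz image therefore comes from $K_*(S/2^a)$. This group injects into $K_*(F\wedge S/2^a)$, where $\bar w$ becomes $w^N$. So the Hurewicz image of $\bar w$ is $v_{h+1}^{Ne}\iota$.

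It follows that $\rho\circ(\bar w\wedge1):\Sigma^{Nd}M\to M$ acts on $K_*M$ as $v_{h+1}^{Ne}$. Its degree is $2^rD$ with $D=2^{a+s}d$.
\end{proof}

\subsection{Computations in high dimensions}

Let $L_1$ denote localization with respect to $2$-local $K$-theory, and let $W$ be the cofibre of $S/2^\infty\to L_1(S/2^\infty)$. We use two facts from \cite[\S8]{Rav84}. First,
$$BP_*W=BP_*/(2^\infty,v_1^\infty).$$
Second, for $k>0$ the group $\pi_{k+1}L_1(S/2^\infty)\cong\pi_kL_1S$ is finite of rank at most $2$. Hence for $n>0$ the two connecting maps give a homomorphism of finite groups
\begin{equation}\label{delta}
\Delta:\pi_{2n+2}W\to(\pi_{2n}^s)_{(2)},\qquad\rk(\ker\Delta)\leq2 .
\end{equation}
Write $H:\pi_*W\to BP_*W$ for the Hurewicz homomorphism.

Let $A:\Sigma^8S/4\to S/4$ be an Adams map, that is, a map inducing an isomorphism in $K$-theory \cite[\S12]{Ada}. Apply Theorem \ref{linear} with $Z=S/4$ and $v=A$. By taking iterates we may assume that $D=2E$ with $E$ divisible by $4$. We fix this integer $E$.

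\begin{defn}
Let $m\geq1$. An integer $j\geq1$ is \emph{admissible for $m$} if $2^rE$ divides $m+j$ for some $r$ with $2^r\geq j$. Let $a(m)$ be the number of such $j$.
\end{defn}

An admissible $j$ satisfies $j\equiv-m\pmod 4$ and $jE\leq m+j$. In particular $a(m)$ is finite.

\begin{prop}\label{beta}
Let $m\not\equiv3\pmod4$, and let $j$ be admissible for $m$. There is a class $b_{m,j}\in\pi_{2m}W$ with
$$H(b_{m,j})=\frac{\omega}{2v_1^j}\qquad\text{for some }\omega\in BP_*,\ \omega\notin(2,v_1).$$
\end{prop}

\begin{proof}
Write $j=4i-k$ with $k\in\{0,1,2\}$, and $m+j=t2^rE$ with $2^r\geq j\geq i$. The primitives of $BP_*/2$ are $\F_2[v_1]$, so $A$ acts on $BP_*/4$ by an element $u\equiv v_1^4\pmod2$. The cofibre $M$ of $A^i$ has $BP_*M=BP_*/(4,u^i)$. We compose three maps.

First, there is a class in $\pi_{2k}(S/4)$ with Hurewicz image $2v_1^k$. For $k=0$ it is twice the bottom cell, and for $k=1,2$ it is a coextension of $\eta$ and of $2\nu$ respectively. Let $z\in\pi_{2k}M$ be its image.

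Second, Theorem \ref{linear} gives a self map $\phi$ of $M$ of degree $2^rD$. On $BP_*M$ it is multiplication by some $\omega_0\in BP_*$. The map $A$ is zero on $K(2)$-homology for degree reasons, so the bottom class of $K(2)_*M$ is non-zero. Since $\phi$ does not kill this class, $\omega_0\notin(2,v_1)$.

Third, since $A$ is a $K$-equivalence, the map $S/4\to S/2^\infty\to L_1(S/2^\infty)$ extends over $A^i:S/4\to\Sigma^{-8i}S/4$. On cofibres we get $g:M\to\Sigma^{8i}W$ with $g_*(1)=1/(4u^i)$.

The class $b_{m,j}=g\circ\phi^t\circ z$ has degree $t2^rD+2k-8i=2m$ and Hurewicz image $\omega_0^t/(2v_1^j)$. Finally $\omega_0^t\notin(2,v_1)$, because this ideal is prime.
\end{proof}

To detect products with $\eta\sigma$ we use Adams operations.

\begin{prop}\label{detect}
Let $m$ be odd and $b\in\pi_{2m}W$. If $2H(b)=0$ and $v_1^5H(b)\neq0$, then $\eta\sigma b\neq0$.
\end{prop}

\begin{proof}
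In the Adams--Novikov spectral sequence, $\eta$ and $\sigma$ are detected by generators of $\Ext^{1,2}(BP_*)=\Z/2$ and $\Ext^{1,8}(BP_*)=\Z/16$. Up to units these are the images of $v_1/2$ and $(v_1^4+8v_1v_2)/16$ under the connecting map of $BP_*\to BP_*\otimes\mathbb{Q}\to BP_*/2^\infty$ \cite[\S\S5.2--5.3]{Rav}. So $\eta\sigma b$ is represented by their product with $H(b)$, which lies in $\Ext^{2,2m+10}(BP_*W)$. As $BP_*W$ is concentrated in even degrees, $d_2=0$ and no differential reaches filtration $2$. It suffices to show that this product is non-zero.

Let $\Gamma=\{\pm1\}\times5^{\Z}\subset\Z_{(2)}^\times$. The stable Adams operations $\psi^k$, $k\in\Gamma$, are multiplicative operations on $BP$ \cite{Ara}. They make every $BP_*BP$-comodule $L$ a graded $\Gamma$-module in which primitives are invariant. This functor is exact, so it gives restriction maps
$$\Ext^{s,t}(L)\to H^s(\Gamma;L_t),$$
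compatible with products and connecting maps. On $BP_*$, $BP_*\otimes\mathbb{Q}$ and $BP_*W$, the operation $\psi^k$ acts in degree $2l$ as multiplication by $k^l$.

The two generators therefore restrict to the cocycles
$$k\mapsto\frac{k-1}{2}\,v_1,\qquad k\mapsto\frac{k^4-1}{16}\,(v_1^4+8v_1v_2).$$
Modulo $2$ these are $v_1\chi$ and $v_1^4\zeta$, where $\chi,\zeta\in\mathrm{Hom}(\Gamma,\F_2)$ form the basis dual to $-1,5$. Put $P=BP_{2m+10}W$ and $\xi=v_1^5H(b)\in P$. Since $2H(b)=0$, our product restricts to the image of $\chi\zeta\in H^2(\Gamma;\F_2)$ under the map $\F_2\to P$ sending $1$ to $\xi$.

We compute $H^*(\Gamma;P)$ from the tensor product of the standard resolutions for $\{\pm1\}$ and $\Z$. This gives a double complex with $P$ in each bidegree $(i,j)$, for $i\geq0$ and $j\in\{0,1\}$. As $m+5$ is even, $-1$ acts trivially on $P$, and the horizontal differentials are $0,2,0,2,\dots$. The vertical differentials are $\pm(5^{m+5}-1)$. Our class is $\xi$ in bidegree $(1,1)$. If it were a coboundary, there would be an element $\xi'$ in bidegree $(1,0)$ with $2\xi'=0$ and $\pm(5^{m+5}-1)\xi'=\xi$. Since $5^{m+5}-1$ is even, this would force $\xi=0$.
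\end{proof}

\begin{theorem}\label{rank}
If $n>0$ is divisible by $4$, then $\rk I(\CP^n)\geq a(n-3)-4$.
\end{theorem}

\begin{proof}
Put $m=n-3\equiv1\pmod4$. Every admissible $j$ is congruent to $3$ modulo $4$, so at least $a(m)-1$ of them satisfy $j\geq7$. Let $b$ be a non-empty sum of distinct classes $b_{m,j}$ with $j\geq7$, and let $j_0$ be the largest index that occurs. Then $2H(b)=0$ and
$$v_1^{j_0-1}H(b)=\frac{\omega}{2v_1}\neq0 .$$
By Proposition \ref{detect}, $\eta\sigma b\neq0$. So the classes $\eta\sigma b_{m,j}$ span an elementary abelian subgroup of $\pi_{2n+2}W$ of rank at least $a(m)-1$.

By \eqref{delta}, and because $\im J$ is cyclic, the image of this subgroup in $\pi_{2n}^s/\im J$ has rank at least $a(m)-4$. It consists of multiples of $\eta$. By Proposition \ref{dies}(a) and Theorem \ref{red}(iii), it lies in $I(\CP^n)$.
\end{proof}

It remains to count. This is where the linearity in Theorem \ref{linear} matters: each scale $2^r$ contributes an admissible $j$ with a probability that does not tend to zero.

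\begin{lemma}\label{count}
There is $c>0$ such that $a(m)\geq c\log m$ for almost all $m$.
\end{lemma}

\begin{proof}
Choose $s$ with $2^s\geq E$, and put $u=\lfloor m/E\rfloor$. Suppose that the binary expansion of $u$ has the digit $0$ in position $r\geq s$, and the digit $1$ in positions $r-1,\dots,r-s$. Let $u'$ be the least multiple of $2^r$ exceeding $u$. Then $u'-u\leq2^{r-s}$, so $j=Eu'-m$ satisfies $1\leq j\leq2^r$ and is admissible. Since $u'$ is an odd multiple of $2^r$, different $r$ give different $j$. So $a(m)$ is at least the number of occurrences in $u$ of the word $01\cdots1$ of length $s+1$.

Given $T$, let $L$ be least with $2^{(s+1)L}>T$. Cut the digits of each $u<2^{(s+1)L}$ into $L$ blocks of length $s+1$. For uniformly random $u$, the blocks equal the given word independently, each with probability $2^{-s-1}$. By Hoeffding's inequality, the proportion of $u$ with fewer than $2^{-s-2}L$ such blocks is at most $\exp(-2^{-2s-3}L)$. Now $2^{(s+1)L}=O(T)$ and $L\geq\log_2T/(s+1)$, and each $u$ comes from at most $E$ values of $m$. The lemma follows.
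\end{proof}

For the other residue classes we combine Proposition \ref{dies} with known periodic families.

\begin{prop}\label{prog}
{\rm(i)} If $n\equiv13\pmod{96}$, then $I(\CP^n)\supseteq\Z/2$.\\
{\rm(ii)} If $n\equiv15\pmod{72}$, then $I(\CP^n)\supseteq\Z/3$.\\
{\rm(iii)} Let $p\geq7$ be prime and let $t>0$ satisfy $p\nmid t(t^2-1)$. If $n=t(p^3-1)-p^2-1$, then $I(\CP^n)\supseteq\Z/p$.
\end{prop}

\begin{proof}
Carrick and Davies \cite[Theorem A, degree 26]{CD} show that $\pi^s_{26+192t}$ contains a non-zero multiple of $\nu^2$ for every $t\geq0$. The $3$-primary class $\beta_1^2\beta_{9t+1}\in\pi^s_{30+144t}$ is non-zero, being detected in $\mathit{tmf}$ \cite{BS}. Under the hypotheses of (iii), $\alpha_1\gamma_t\in\pi^s_{2n}$ has order $p$ \cite{KaSh}, and $n+1\equiv-t\not\equiv0\pmod p$. In each case $\im J$ is zero in that degree at the prime in question. Now apply parts (b), (e) and (d) of Proposition \ref{dies}, and Theorem \ref{red}(iii).
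\end{proof}

In (iii), even values of $t$ give $n\equiv2\pmod 4$. Theorems \ref{low} and \ref{rank}, Lemma \ref{count} and Proposition \ref{prog} therefore yield our main result.

\begin{theorem}\label{summary}
{\rm(i)} There are constants $c,\delta>0$ such that
$$I(\CP^n)\supseteq(\Z/2)^{\lceil c\log n\rceil}$$
for all but $O(T^{1-\delta})$ of the integers $n\leq T$ divisible by $4$.\\
{\rm(ii)} Each of the other three residue classes modulo $4$ contains an infinite arithmetic progression on which $I(\CP^n)\neq0$.\\
{\rm(iii)} $I(\CP^n)$ is $0$ for $n=9,11$, is $\Z/2$ for $n=10,12,13,14$, and is $\Z/3$ for $n=15$.
\end{theorem}

The classes $\eta\sigma\Delta(b_{m,j})$ used for (i) lie only in stems divisible by $8$, and the first question of Problem \ref{problem} remains open.

\section{Geometric applications}

By Theorem \ref{low}, the sixteen oriented manifolds $\CP^9\#\Sigma$ with $\Sigma\in\Theta_{18}$ are pairwise non-diffeomorphic. In general the manifolds $\CP^n\#\Sigma$ are classified by $\Theta_{2n}/I(\CP^n)$, and we now show that this group is usually large too. Hou, Kong and Xu \cite{HKX} show by an Adams--Novikov computation that $\beta$-elements give spheres outside the inertia group. We use the same principle, and derive it from (C3).

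\begin{theorem}\label{index}
If $n\geq 3$ and $n\not\equiv2\pmod4$, then
$$\rk\big(\Theta_{2n}/I(\CP^n)\big)\geq a(n+1)-4 .$$
Hence, for some $c>0$ and almost all $n\not\equiv2\pmod4$, there are at least $n^c$ pairwise non-diffeomorphic manifolds of the form $\CP^n\#\Sigma$.
\end{theorem}

\begin{proof}
Identify $SG$ with the base point component of $\Omega^\infty S$. The map $C\to SG_{(2)}$ is then adjoint to a map $\Sigma^\infty C\to S$. The source is rationally trivial, and it is $K$-acyclic by (C3). So the map lifts first to $\Sigma^{-1}S/2^\infty$ and then to $\Sigma^{-2}W$. This gives a homomorphism
$$\ell:\pi_{2n}C\to\pi_{2n+2}W$$
such that $\Delta\ell$ is the inclusion in (C2). By (C2) and \eqref{delta}, the cokernel of $\ell$ has rank at most $3$.

The elements $H(b_{n+1,j})$ have poles of different orders in $v_1$, so they are linearly independent. Hence the image of $H\ell$ has rank at least $a(n+1)-3$. The torsion subgroup of $\pi_{2n}(G/Top)$ has order at most $2$, so $\Theta_{2n}\cap\pi_{2n}C$ has index at most $2$ in $\pi_{2n}C$. Its image under $H\ell$ therefore has rank at least $a(n+1)-4$.

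On the other hand, by Theorem \ref{red}(ii) each element of $I(\CP^n)\cap\pi_{2n}C$ is a map $S^{2n}\to C$ which factors through $\Sigma\CP^{n-1}$. The reduced $BP$-homology of this space lies in odd degrees, so $H\ell$ vanishes on such elements. This proves the inequality, and Lemma \ref{count} gives the last statement.
\end{proof}

Exotic spheres of even dimension are known in many explicit residue classes; see \cite{BMQ,CD}. For odd $m\geq7$ with $m\neq 2^k-3$, there is an exotic $m$-sphere bounding a parallelizable manifold \cite{KM,Bro}. With Theorem \ref{index} this gives the following.

\begin{cor}
For almost all $m\not\equiv4\pmod8$, the sphere $S^m$ has an exotic smooth structure. For some $c>0$ and almost all even $m\not\equiv 4\pmod 8$, the groups $\Theta_m$ and $\pi_m^s$ have $2$-rank at least $c\log m$.
\end{cor}

The construction of Farrell and Jones \cite{FJ}, in the form \cite[Theorem 1.4]{Kas}, starts from any $\Sigma\in\Theta_{2n}$ outside $I(\CP^n)$ and any $\varepsilon>0$. It produces a closed complex hyperbolic manifold $M$ of complex dimension $n$ such that $M\#\Sigma$ is not diffeomorphic to $M$, and $M\#\Sigma$ has a metric with sectional curvatures in $[-4-\varepsilon,-1+\varepsilon]$. Theorem \ref{index} supplies such a $\Sigma$.

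\begin{cor}
For almost all $n\not\equiv2\pmod4$ the following holds. For every $\varepsilon>0$ there is a closed Riemannian $2n$-manifold, with sectional curvatures in $[-4-\varepsilon,-1+\varepsilon]$, which is homeomorphic but not diffeomorphic to a complex hyperbolic manifold.
\end{cor}

\end{document}
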